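# The Prym–Green conjecture fails in every genus $2^k\ge 8$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Prym-canonical curve of genus $g=2^k\ge 8$ has an extra syzygy. This was known only for $g=8$. The cause is a hidden Poincaré duality, which makes the middle Koszul differential skew-symmetric whenever $4\mid g$. The same mechanism disproves a conjecture on generic Koszul modules in every dimension $2^k+1\ge 9$.

## 1. Introduction

We work over $\mathbb C$. A *Prym curve* is a smooth projective curve $C$ with a line bundle $\eta$ of order two. The Prym–Green conjecture of Farkas and Ludwig [FL] predicts that a general Prym curve of genus $g\ge6$, embedded by $K_C\otimes\eta$, has a natural minimal free resolution. For $g=2m$ this is equivalent to
$$K_{m-2,1}(C,K_C\otimes\eta)=K_{m-3,2}(C,K_C\otimes\eta)=0 .$$

**Previous results.**

- Farkas and Kemeny [FK1] proved the conjecture in odd genus.
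- Chiodo, Eisenbud, Farkas and Schreyer [CEFS] verified it by computer for even $g\le18$, except for $g=8,16$, where their examples had extra syzygies. They suggested that it fails when $8\mid g$, or perhaps when $g$ is a power of $2$. Failure for all $g=2^k\geq 8$ is stated as an expectation in [FK2].
- Colombo, Farkas, Verra and Voisin [CFVV] proved failure for $g=8$.
- Payne and Willwacher [PW] verified the conjecture for even $20\le g\le30$. Their paper (October 2026) lists the failure in genus $16$, and the existence of any further exception, as open.

**Theorem A.** *Let $g=2m\ge 8$ be a power of $2$. For every Prym curve of genus $g$, both $K_{m-2,1}(C,K_C\otimes\eta)$ and $K_{m-3,2}(C,K_C\otimes\eta)$ are nonzero. Hence the Prym–Green conjecture is false in genus $g$.*

This follows from a structure theorem valid in all even genera. For $C$ of genus $g=2m\ge6$ and $\eta\in\operatorname{Pic}^0(C)$, call $(C,\eta)$ *admissible* if

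- **(a)** $C$ has no $g^1_m$, and
- **(b)** $H^0(\eta(E))=0$ for every effective divisor $E$ of degree at most $m-1$.

Condition (b) says that $\eta\notin C_{m-1}-C_{m-1}$, so it is invariant under $\eta\mapsto\eta^{-1}$. Prym curves are admissible outside codimension two (Lemma 5.1).

**Theorem B.** *Let $g=2m\ge6$.*

1. *For every admissible pair, $K_{m-3,2}(C,K_C\otimes\eta)^\vee\cong K_{m-2,1}(C,K_C\otimes\eta^{-1})$.*
2. *In a family of admissible Prym curves, $K_{m-2,1}$ and $K_{m-3,2}$ are étale locally the kernel and cokernel of a square matrix $\Phi$ of regular functions with $\Phi^{T}=(-1)^{m+1}\Phi$.*
3. *If $4\mid g$, then for every admissible Prym curve*
$$\dim K_{m-2,1}(C,K_C\otimes\eta)\equiv\binom{2m-3}{m}\pmod 2 .$$
*This number is odd exactly when $g$ is a power of $2$.*

With the results quoted above, it follows that for $6\le g\le33$ the conjecture fails exactly for $g=8,16,32$. We do not prove the conjecture in the remaining even genera.

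Our last result concerns the Koszul module $W(V,K)$ of a subspace $K\subseteq\bigwedge^2V$, where $\dim V=n$. Aprodu, Farkas, Raicu and Suciu [AFRS, Conjecture 1.7] proposed that $W_{n-4}(V,K)=0$ for $n\geq 6$ and general $K$ of dimension $2n-2$. They observed that this vanishing fails for $n=5$ and $n=9$, and they expected a link with the Prym–Green conjecture.

**Theorem C.** *Let $n\ge5$ be odd and $\dim K=2n-2$. If the resonance variety of $(V,K)$ is $\{0\}$, then $\dim W_{n-4}(V,K)\equiv\binom{2n-5}{n-4}\pmod 2$. If $n-1$ is a power of $2$, then $W_{n-4}(V,K)\ne0$ for every $K$ of dimension $2n-2$.*

For $n=m+1$ the binomial coefficients in Theorems B and C coincide.

**Method.** The guiding idea comes from Suciu [S, §§5, 7, 8]. Poincaré duality makes a differential on an algebra self-dual. The middle map can then be skew-symmetric, and the parity of its rank forces cohomology to be nonzero. Suciu uses this to show that a $3$-dimensional Poincaré duality algebra with positive even $b_1$ is everywhere resonant.

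The Prym-canonical ring is not Gorenstein, so the duality has to be found elsewhere. We construct a filtered differential graded algebra on the symmetric product $C_m$. The cohomology of its associated graded satisfies Poincaré duality and contains the two Koszul groups.

The use of Hilbert schemes and symmetric products for syzygies goes back to Voisin [V] and Ein–Lazarsfeld [EL]. The invariance of parity in families is in the spirit of Mumford [M]. A different symmetry explains the exceptions to the Torsion Bundle Conjecture in [CEFS].

## 2. Standard facts

For a line bundle $\xi$ on $C$, let $\xi^{(d)}$ be the line bundle on $C_d$ obtained by descending $\xi^{\boxtimes d}$. Let $\xi^{[d]}$ be the rank $d$ bundle with fibres $H^0(\xi|_D)$. The invariant and anti-invariant parts of the Künneth formula give the following, naturally in $\xi$ and in families.

**(K1)** If $H^0(\xi)=0$, then $R\Gamma(C_d,\xi^{(d)})\cong\bigwedge^dH^1(\xi)[-d]$.

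**(K2)** If $H^1(\xi)=0$, then evaluation gives $\bigwedge^dH^0(\xi)\cong R\Gamma(C_d,\det\xi^{[d]})$.

Let $L$ be globally generated with $H^1(L)=0$, and put $M_L=\ker(H^0(L)\otimes\mathcal O\to L)$. The usual kernel bundle description of Koszul cohomology reads:

**(K3)** $K_{p,1}(C,L)=\operatorname{coker}\big(\bigwedge^{p+1}H^0(L)\to H^0(\bigwedge^pM_L\otimes L)\big)$ and $K_{p-1,2}(C,L)=H^1(\bigwedge^pM_L\otimes L)$.

Tensor and symmetric powers of complexes follow the Koszul sign rule. In particular, $\operatorname{Sym}^q(N[-1])=\bigwedge^qN[-q]$ for a vector bundle $N$.

## 3. A filtered algebra on the symmetric product

Fix an admissible pair $(C,\eta)$. Put $X=C_m$ and $S=\eta^{(m)}$. Let $\mathcal D\subset X\times C$ be the universal divisor and $p:X\times C\to X$ the projection.

By (a), $h^0(\mathcal O(D))=1$ for all $D\in X$. So $N=R^1p_*\mathcal O(\mathcal D)$ is a vector bundle of rank $m$. Since $p_*\mathcal O_{\mathcal D}(\mathcal D)=T_X$, there is an exact sequence $0\to T_X\to H^1(\mathcal O_C)\otimes\mathcal O_X\to N\to0$. Hence
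$$\det N\cong\omega_X\otimes\det H^0(K_C)^\vee. \tag{1}$$

Choose a point $x_0\in C$ and an integer $d\gg0$. The complex of vector bundles
$$P=\big[\,p_*\mathcal O(\mathcal D+dx_0)\to p_*\big(\mathcal O(\mathcal D+dx_0)|_{X\times dx_0}\big)\,\big],$$
placed in degrees $0$ and $1$, represents $Rp_*\mathcal O(\mathcal D)$. The canonical section of $\mathcal O(\mathcal D)$ gives a nowhere vanishing cocycle $e:\mathcal O_X\to P$, and $P/\mathcal O_X\to N[-1]$ is a quasi-isomorphism.

Set $\mathcal F_q=\operatorname{Sym}^qP$. Multiplication by $e$ gives inclusions
$$\mathcal O_X=\mathcal F_0\subset\mathcal F_1\subset\mathcal F_2\subset\cdots .$$
They are compatible with the graded-commutative products $\mathcal F_a\otimes\mathcal F_b\to\mathcal F_{a+b}$. There are multiplicative quasi-isomorphisms
$$\mathcal F_q/\mathcal F_{q-1}=\operatorname{Sym}^q(P/\mathcal O_X)\longrightarrow\textstyle\bigwedge^qN[-q]. \tag{2}$$

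**Proposition 3.1.**

1. *The inclusions $\mathcal F_0\subset\mathcal F_{m-1}$ and $\mathcal F_1\subset\mathcal F_{m-2}$ induce isomorphisms on $\mathbb H^*(X,-\otimes S)$.*
2. *Put $L=K_C\otimes\eta^{-1}$. Then $H^{m-1}(X,N\otimes S)\cong K_{m-2,1}(C,L)$ and $H^m(X,N\otimes S)\cong K_{m-3,2}(C,L)$. The other cohomology groups of $N\otimes S$ vanish.*

*Proof.* Put $s=m-1$. For $0\le q\le s$ let
$$H_q=\mathbb H^*(X,P^{\otimes q}\otimes S).$$
The symmetric group $\mathfrak S_q$ acts on $H_q$, and $\mathbb H^*(\mathcal F_q\otimes S)=H_q^{\mathfrak S_q}$. Tensoring with copies of $e$ gives maps $H_q\to H_{q'}$ for $q\le q'$. The map induced by $\mathcal F_q\subset\mathcal F_{q'}$ is this map followed by averaging over $\mathfrak S_{q'}$.

*Step 1: projecting to the other factor.* By Künneth,
$$H_q=H^*\big(X\times C^q,\ S\otimes\mathcal O(\mathcal D_1+\dots+\mathcal D_q)\big),$$
where $\mathcal D_i$ is the pullback of $\mathcal D$ using the $i$-th factor.

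Let $\mathcal Q_q$ be the bundle on $C^q$ with fibres $H^1(\eta(x_1+\dots+x_q))$. By (b) it has rank $2m-1-q$. On $X\times\{(x_1,\dots,x_q)\}$ the line bundle above restricts to $(\eta(x_1+\dots+x_q))^{(m)}$. So (K1) gives
$$H_q^{\,i}=H^{i-m}\big(C^q,\textstyle\bigwedge^m\mathcal Q_q\big). \tag{3}$$
This identification is equivariant for the natural linearization of $\mathcal Q_q$, which is pulled back from $C_q$. The map $H_q\to H_{q'}$ is induced by pullback and the natural surjection from the pullback of $\mathcal Q_q$ onto $\mathcal Q_{q'}$.

*Step 2: $H_q\to H_s$ is an isomorphism onto the invariants of the group $\mathfrak S_{s-q}$ permuting the last $s-q$ factors.*

The bundle $\mathcal Q_s$ has rank $m$ and descends to a bundle $\mathcal Q$ on $C^q\times C_{s-q}$. The invariants are $H^{*-m}(C^q\times C_{s-q},\det\mathcal Q)$. It suffices to show that $\bigwedge^m\mathcal Q_q\to R\mathrm{pr}_{1*}\det\mathcal Q$ is an isomorphism, and this can be checked on fibres.

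Fix $E=x_1+\dots+x_q$, and put $\xi=L(-E)$ and $V_E=H^0(\xi)=H^1(\eta(E))^\vee$. By (b) we have $H^1(\xi)=0$ and an exact sequence on $C_{s-q}$:
$$0\to\mathcal Q^\vee\to V_E\otimes\mathcal O\to\xi^{[s-q]}\to0 .$$
After tensoring with $\det V_E$, the map $\bigwedge^mV_E^\vee\otimes\mathcal O\to\det\mathcal Q$ becomes, up to sign, the evaluation map $\bigwedge^{s-q}V_E\otimes\mathcal O\to\det\xi^{[s-q]}$. Now apply (K2).

*Step 3: proof of (1).* By Step 2,
$$\mathbb H^*(\mathcal F_q\otimes S)=H_s^{\mathfrak S_q\times\mathfrak S_{s-q}},$$
and the transition maps are averaging operators. The map from $q=0$ to $q=s$ is the identity of $H_s^{\mathfrak S_s}$.

The map from $q=1$ to $q=s-1$ is the averaging map
$$H_s^{\mathfrak S_1\times\mathfrak S_{s-1}}\to H_s^{\mathfrak S_{s-1}\times\mathfrak S_1}.$$
Decompose $H_s$ into irreducible representations. Only trivial and standard summands have vectors fixed by $\mathfrak S_{s-1}$, and each has one line of them. On a trivial summand the map is the identity. A standard summand is spanned by permuted vectors $v_1,\dots,v_s$ with sum zero, and the map sends $v_1$ to $-v_s/(s-1)\ne0$. So it is an isomorphism.

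*Step 4: proof of (2).* The map from $q=0$ to $q=1$ is an inclusion of invariants, hence injective. By (2), its cokernel in degree $i+1$ is $H^i(N\otimes S)$.

We have $\mathcal Q_0=H^0(L)^\vee$ and $\mathcal Q_1=M_L^\vee$, of ranks $2m-1$ and $2m-2$. After tensoring with $\det H^0(L)$, the map $\bigwedge^m\mathcal Q_0\otimes\mathcal O_C\to\bigwedge^m\mathcal Q_1$ becomes the Koszul map
$$\textstyle\bigwedge^{m-1}H^0(L)\otimes\mathcal O_C\to\bigwedge^{m-2}M_L\otimes L .$$
Now apply (3) and (K3). ∎

**Proof of Theorem B(1).** By Proposition 3.1(1), $R\Gamma((\mathcal F_{m-1}/\mathcal F_0)\otimes S)=0$ and $R\Gamma((\mathcal F_{m-2}/\mathcal F_0)\otimes S)\cong R\Gamma(N\otimes S)[-1]$. The connecting map for $\mathcal F_{m-2}/\mathcal F_0\subset\mathcal F_{m-1}/\mathcal F_0$ therefore gives
$$R\Gamma\big(\textstyle\bigwedge^{m-1}N\otimes S\big)\cong R\Gamma(N\otimes S)[m-1]. \tag{4}$$
By (1) and Serre duality, $H^0$ of the left side is dual to $H^m(N\otimes S^{-1})$. Apply Proposition 3.1(2) to $\eta$ and to $\eta^{-1}$. ∎

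## 4. Skew-symmetry

Let $\pi:\mathcal C\to U$ be a family of admissible Prym curves over a smooth variety or Deligne–Mumford stack. Assume that it has a section and that $\eta^2\cong\mathcal O_{\mathcal C}$. Both can be arranged étale locally. Let $f:\mathcal X\to U$ be the relative $m$-th symmetric product, and let $\lambda=\det\pi_*\omega_\pi$.

The constructions of §3 make sense on $\mathcal X$, and now $S^2\cong\mathcal O$. Their derived direct images are perfect and commute with base change. So Proposition 3.1(1) and the isomorphism (4) hold for $Rf_*$. Define
$$\mathcal G=Rf_*(N\otimes S)[m-1].$$
Its derived fibre at $(C,\eta)$ has cohomology $K_{m-2,1}(C,K_C\otimes\eta)$ in degree $0$ and $K_{m-3,2}(C,K_C\otimes\eta)$ in degree $1$, and no other cohomology. By (1), (4) and relative duality,
$$\mathcal G\cong\mathcal G^\vee\otimes\lambda^{-1}[-1]. \tag{5}$$

The next proposition proves Theorem B(2).

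**Proposition 4.1.** *Let $(R,\mathfrak m)$ be the local ring at a closed point of an étale chart of $U$. Then $\mathcal G_R$ is represented by a complex $R^t\xrightarrow{\Phi}R^t$ in degrees $0,1$ with $\Phi^T=(-1)^{m+1}\Phi$.*

*Proof.* Fix a finite affine cover of $\mathcal X_R$. Write $\check C(-)$ for the total Čech complex, and put $F_q=\check C(\mathcal F_q\otimes S)$. A *model* of a complex is a quasi-isomorphism to it from a bounded complex of finite free $R$-modules. A model is *minimal* if its differential vanishes modulo $\mathfrak m$. Every perfect complex has a minimal model.

*Step 1: a filtered model.* Suppose $F'\subset F$ is a subcomplex, with models $\iota:E'\to F'$ and $G\to F/F'$. Then $F$ has a compatible model containing $E'$ with quotient $G$.

To see this, lift $G\to F/F'$ to a graded map $\sigma:G\to F$. Then $d\sigma-\sigma d$ is a $1$-cocycle in $\operatorname{Hom}^\bullet(G,F')$. So it equals $\iota\theta+dh-hd$ for a $1$-cocycle $\theta\in\operatorname{Hom}^\bullet(G,E')$ and a graded map $h:G\to F'$. Give $E'\oplus G$ the differential $(x,y)\mapsto(dx+\theta y,dy)$, and map it to $F$ by $(x,y)\mapsto\iota x+(\sigma-h)y$.

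Now choose minimal models
$$E_0\to F_0,\qquad A\to F_1/F_0,\qquad B\to F_{m-1}/F_{m-2}.$$
The construction gives a model $E_1=E_0\oplus A$ of $F_1$. By Proposition 3.1 it is also a model of $F_{m-2}$. A second application gives a model $E=E_0\oplus A\oplus B$ of $F_{m-1}$.

We have $A\simeq\mathcal G_R[-m]$ and $B\simeq\mathcal G_R[1-m]$. By minimality, $A$ lies in degrees $m,m+1$ and $B$ lies in degrees $m-1,m$. By Proposition 3.1 the complex
$$E/E_0:\qquad B^{m-1}\xrightarrow{(\psi,\varphi)}A^m\oplus B^m\longrightarrow A^{m+1}$$
is exact. Here $\varphi$ is the differential of $B$. This complex stays exact modulo $\mathfrak m$, where the differentials of $A$ and $B$ vanish. Hence $\psi$ is an isomorphism.

*Step 2: a graded-symmetric pairing.* Cup product and $S^2\cong\mathcal O$ give a chain map
$$E\otimes E\to Y:=\check C(\mathcal F_{2m-2}/\mathcal F_{m-1}).$$
Since $m\ge3$, it kills the subcomplex $I=E_0\otimes E+E\otimes E_0+E_1\otimes E_1$.

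The graded pieces (2) are acyclic for $q>m$, so $Y\simeq R\Gamma(\det N)[-m]$. After trivializing $\lambda$ over $R$, the trace map gives a morphism $Y\to R[-2m]$ in the derived category. The complex $(E\otimes E)/I$ is bounded and free. So the composite morphism is represented by a chain map
$$\beta:(E\otimes E)/I\to R[-2m].$$
Define
$$\langle x,y\rangle=\tfrac12\big(\beta(x\otimes y)+(-1)^{|x||y|}\beta(y\otimes x)\big).$$
This is a graded-symmetric chain pairing on $E/E_0$, and $\langle A,A\rangle=0$.

We claim that it pairs $A^m$ and $B^m$ perfectly. Both $A\otimes B$ and $B\otimes A$ are subcomplexes of $(E\otimes E)/I$. Because (2) is multiplicative, the restrictions of $\beta$ to them represent the wedge product of $N\otimes S$ and $\bigwedge^{m-1}N\otimes S$, followed by the trace.

Modulo $\mathfrak m$ these subcomplexes have zero differential. So the restrictions of $\beta$ become exactly the cup product pairings on the cohomology of the closed fibre $X$. Cup product on the hypercohomology of $\bigoplus_q\bigwedge^qN[-q]\otimes(\mathcal O\oplus S)$ is graded-commutative for the total degree. Thus symmetrizing does not change these pairings. Modulo $\mathfrak m$, the pairing of $A^m$ with $B^m$ is therefore, up to a nonzero scalar,
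$$H^{m-1}(X,N\otimes S)\times H^1\big(X,\textstyle\bigwedge^{m-1}N\otimes S\big)\to H^m(X,\omega_X).$$
This is perfect by Serre duality, which proves the claim.

*Step 3: the matrix.* For $b,b'\in B^{m-1}$ we have $db\otimes db'=d(b\otimes db')$. Hence
$$0=\langle db,db'\rangle=\langle\psi b,\varphi b'\rangle+\langle\varphi b,\psi b'\rangle+\langle\varphi b,\varphi b'\rangle .$$
Put $\Omega(b,b')=\langle\psi b+\tfrac12\varphi b,\ \varphi b'\rangle$. The pairing is $(-1)^m$-symmetric in degree $m$, so the identity says
$$\Omega(b,b')+(-1)^m\,\Omega(b',b)=0 .$$
The pairing $(b,y)\mapsto\langle\psi b+\tfrac12\varphi b,\,y\rangle$ on $B^{m-1}\times B^m$ is perfect, because $\psi$ is invertible and $\varphi\equiv0$ modulo $\mathfrak m$. In dual bases, the matrix $\Phi$ of $\varphi$ is the matrix of $\Omega$. Since $\mathcal G_R\simeq B[m-1]$, the proof is complete. ∎

## 5. The parity

Assume now that $m\ge4$ is even. Let $\mathcal M$ be the stack of Prym curves of genus $g=2m$ with one marked point. It is smooth and connected. Analytically it is the quotient of Teichmüller space by the stabilizer $\Gamma$, in the pointed mapping class group, of a nonzero class in $H^1(\Sigma_g,\mathbb Z/2)$. The universal curve carries a universal $\eta$, trivialized along the marked section, and $\eta^2\cong\mathcal O$.

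Let $U\subset\mathcal M$ be the open substack of admissible curves.

**Lemma 5.1.** *The complement of $U$ has codimension at least $2$.*

*Proof.* We may forget the marked point. Curves with a map of degree at most $m$ to $\mathbb P^1$ depend on at most $2g+2m-5=3g-5$ parameters.

If (b) fails, then $\eta=\mathcal O(D-E)$ with $D,E$ disjoint and effective of some degree $1\le d\le m-1$. A function with divisor $2D-2E$ has degree $2d$. Its fibres over $0$ and $\infty$ each contribute at least $d$ to the total ramification $2g-2+4d$. So it has at most $2g-2+2d$ other branch points. Up to scaling the function, this leaves at most $2g-3+2d\le3g-5$ parameters. ∎

Thus $U$ is connected and $\operatorname{Pic}U=\operatorname{Pic}\mathcal M$. Skew-symmetric matrices have even rank, so by Proposition 4.1 the parity of $\dim K_{m-2,1}$ is constant on $U$. Let $r$ be the generic value of this dimension. We find $r$ modulo $2$ by computing $\det\mathcal G$ in two ways.

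**Lemma 5.2.** *There is a line bundle $\Lambda$ on $\mathcal M$ with $\det\mathcal G\cong\lambda^{-r}\otimes\Lambda^{2}$.*

*Proof.* Let $T$ be the torsion subsheaf of $\mathcal H^1(\mathcal G)$, and put $\mathcal E=\mathcal H^1(\mathcal G)/T$. After removing a closed substack of codimension at least two, $\mathcal E$ is locally free of rank $r$. By (5), $\mathcal H^0(\mathcal G)\cong\mathcal E^\vee\otimes\lambda^{-1}$.

Over a discrete valuation ring, an alternating matrix is congruent to a direct sum of a zero matrix and blocks $\begin{pmatrix}0&a\\-a&0\end{pmatrix}$. So by Proposition 4.1, $T$ has even length at every point of codimension one. Thus $\det T=\mathcal O(2Z)$ for a divisor $Z$, and
$$\det\mathcal G\cong\lambda^{-r}\otimes(\det\mathcal E)^{-2}\otimes\mathcal O(-2Z).\qquad∎$$

We also write $\lambda$ for its first Chern class.

**Lemma 5.3.** *In $H^2(\Gamma,\mathbb Q)$ we have $c_1(\det\mathcal G)=c\lambda$, where $c$ is an integer and $c\equiv\binom{2m-3}{m}\pmod2$.*

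*Proof.* The relative form of (3) gives, in K-theory,
$$[\mathcal G]=\big[R\pi_*\textstyle\bigwedge^m\mathcal Q_1\big]-\big[\bigwedge^m\mathcal Q_0\big],\qquad\mathcal Q_0=R^1\pi_*\eta .$$
Using the exact sequence $0\to\eta\otimes\omega_\pi^{-1}\to\pi^*\mathcal Q_0\to\mathcal Q_1\to0$, we get
$$[\mathcal G]=\sum_{q=0}^m(-1)^q\big[\textstyle\bigwedge^{m-q}\mathcal Q_0\big]\big[R\pi_*(\eta^q\otimes\omega_\pi^{-q})\big]-\big[\bigwedge^m\mathcal Q_0\big].$$
All terms on the right are defined on the whole of $\mathcal M$.

Rationally $c_1(\eta)=0$. By Mumford's Grothendieck–Riemann–Roch formula, $R\pi_*(\eta^q\otimes\omega_\pi^{-q})$ has rank $-(2q+1)(g-1)$ and first Chern class $(6q^2+6q+1)\lambda$. Likewise $\mathcal Q_0$ has rank $g-1$ and first Chern class $-\lambda$. Therefore $c_1(\bigwedge^j\mathcal Q_0)=-\frac{j}{g-1}\binom{g-1}{j}\lambda$, and
$$c=\sum_{q=0}^m(-1)^q\binom{2m-1}{m-q}\Big(6q^2+6q+1+(m-q)(2q+1)\Big)+\binom{2m-2}{m-1}.$$
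The expression in large parentheses equals $8\binom q2+(2m+9)q+(m+1)$. Taking the coefficient of $x^m$ in $(1+x)^{2m-1}(-x)^j(1+x)^{-j-1}$ gives
$$\sum_q(-1)^q\binom qj\binom{2m-1}{m-q}=(-1)^j\binom{2m-2-j}{m-j}.$$
Hence
$$c=8\binom{2m-4}{m-2}-(2m+9)\binom{2m-3}{m-1}+(m+1)\binom{2m-2}{m}+\binom{2m-2}{m-1}.$$
The first and last terms are even, and $m$ is even. So
$$c\equiv\binom{2m-2}{m}-\binom{2m-3}{m-1}=\binom{2m-3}{m}\pmod 2.\qquad∎$$

As a check, the formula simplifies to $-c=\frac{3(2m+1)}{m}\binom{2m-4}{m-3}$. This is the $\lambda$-coefficient of the virtual Prym–Green divisor computed in [FL, CEFS].

**Lemma 5.4.** *There is a class $z\in H_2(\Gamma,\mathbb Z)$ with $\lambda(z)=1$.*

*Proof.* We use two known facts, both valid for $g\ge8$.

- The group $H^2(\mathrm{Mod}_g,\mathbb Z)=\operatorname{Hom}(H_2(\mathrm{Mod}_g,\mathbb Z),\mathbb Z)$ is infinite cyclic and generated by $\lambda$ [H1, AC].
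- The inclusion of a subsurface of genus $g-1$ with one boundary component induces an isomorphism $H_2(\mathrm{Mod}_{g-1}^1,\mathbb Z)\to H_2(\mathrm{Mod}_g,\mathbb Z)$ [H2].

The nonzero class in $H^1(\Sigma_g,\mathbb Z/2)$ is dual to a nonseparating simple closed curve. Choose the subsurface disjoint from this curve and from the marked point. Then $\mathrm{Mod}_{g-1}^1\to\mathrm{Mod}_g$ factors through $\Gamma$, and the lemma follows. ∎

**Proof of Theorem B(3).** Evaluating Lemmas 5.2 and 5.3 on $z$ gives $c=-r+2\,c_1(\Lambda)(z)$. Since $c_1(\Lambda)$ is an integral class,
$$r\equiv c\equiv\binom{2m-3}{m}\pmod 2 .$$

Write $m=2a$ with $a\ge2$. By Lucas' theorem, $\binom{4a-3}{2a}\equiv\binom{2a-2}{a}\pmod 2$. The latter is odd exactly when $a$ and $a-2$ have no common binary digit $1$. This holds if $a$ is a power of $2$. If $a$ is odd, the two numbers share their last digit. If $a$ is even and not a power of $2$, they share their leading digit. ∎

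**Proof of Theorem A.** By Theorem B(3) and B(1), both groups are nonzero on the dense open substack $U$. Over all of $\mathcal M$, each space $H^0((K_C\otimes\eta)^q)$ has constant dimension. So the Koszul groups are the fibrewise cohomology of complexes of vector bundles, and their dimensions are upper semicontinuous. They are therefore nonzero everywhere. ∎

## 6. Koszul modules

Let $\mathbf G$ be the Grassmannian of two-dimensional quotients of $V$, with tautological quotient bundle $Q$. Then $K\subseteq\bigwedge^2V=H^0(\mathcal O_{\mathbf G}(1))$. We use two facts from [AFPRW] (see also [F, §2]). The resonance variety of $(V,K)$ is $\{0\}$ exactly when $K$ has no base point on $\mathbf G$. Moreover,
$$W_k(V,K)=\operatorname{coker}\big(K\otimes H^0(\operatorname{Sym}^kQ)\to H^0(\operatorname{Sym}^kQ(1))\big). \tag{6}$$

**Proof of Theorem C.** Put $k=n-4$, which is odd. If $K$ has a base point, then (6) is nonzero, because $\operatorname{Sym}^kQ(1)$ is globally generated. So assume that $K$ has no base point. Since $\dim\mathbf G=2n-4$, we can write $K=K'\oplus\mathbb C\kappa$ with $K'$ base point free of dimension $2n-3$.

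The Plücker ring $A=\bigoplus_jH^0(\mathcal O_{\mathbf G}(j))$ is Gorenstein of dimension $2n-3$, with canonical module $A(-n)$. Hence $\bar A=A/K'A$ is Artinian Gorenstein with socle degree $n-3=k+1$.

Let $M=\bigoplus_jH^0(\operatorname{Sym}^kQ(j))$. By Bott's theorem, $M_j=0$ for $j<0$, and $\operatorname{Sym}^kQ(j)$ can have intermediate cohomology only if $j\le1-n$ and $k+j\ge-1$. These inequalities are incompatible for $k=n-4$. So $M$ is a maximal Cohen–Macaulay module.

The determinant on $Q$ induces a perfect skew-symmetric pairing $\operatorname{Sym}^kQ\otimes\operatorname{Sym}^kQ\to\mathcal O(k)$. It identifies $M(-k)$ with $\operatorname{Hom}_A(M,A)$. Since $\operatorname{Ext}^{>0}_A(M,A)=0$, this identification survives reduction modulo the regular sequence $K'$. For $\bar M=M/K'M$, duality over $\bar A$ therefore gives a perfect pairing
$$\bar M_0\times\bar M_1\to\bar A_{k+1}\cong\mathbb C .$$

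The form $(x,y)\mapsto\langle x,\kappa y\rangle=\kappa\langle x,y\rangle$ on $\bar M_0=\operatorname{Sym}^kV$ is skew-symmetric. Its corank is the dimension of $\operatorname{coker}(\kappa:\bar M_0\to\bar M_1)$, and this cokernel is $W_k(V,K)$ by (6). Thus
$$\dim W_{n-4}(V,K)\equiv\dim\operatorname{Sym}^{n-4}V=\binom{2n-5}{n-4}\pmod2 .$$
With $m=n-1$, the right side is $\binom{2m-3}{m}$. By §5, it is odd exactly when $n-1$ is a power of $2$. ∎

## References

- [AC] E. Arbarello, M. Cornalba, *The Picard groups of the moduli spaces of curves*, Topology 26 (1987).
- [AFPRW] M. Aprodu, G. Farkas, Ş. Papadima, C. Raicu, J. Weyman, *Topological invariants of groups and Koszul modules*, Duke Math. J. 171 (2022).
- [AFRS] M. Aprodu, G. Farkas, C. Raicu, A. Suciu, *The effective Chen ranks conjecture*, arXiv:2512.10160.
- [CEFS] A. Chiodo, D. Eisenbud, G. Farkas, F.-O. Schreyer, *Syzygies of torsion bundles and the geometry of the level ℓ modular variety over $\overline{\mathcal M}_g$*, Invent. Math. 194 (2013).
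- [CFVV] E. Colombo, G. Farkas, A. Verra, C. Voisin, *Syzygies of Prym and paracanonical curves of genus 8*, Épijournal Géom. Algébrique 1 (2017).
- [EL] L. Ein, R. Lazarsfeld, *The gonality conjecture on syzygies of algebraic curves of large degree*, Publ. Math. IHÉS 122 (2015).
- [F] G. Farkas, *Syzygies and Koszul modules in geometry*, arXiv:2602.22493.
- [FK1] G. Farkas, M. Kemeny, *The generic Green–Lazarsfeld secant conjecture*, Invent. Math. 203 (2016).
- [FK2] G. Farkas, M. Kemeny, *The Prym–Green conjecture for torsion line bundles of high order*, Duke Math. J. 166 (2017).
- [FL] G. Farkas, K. Ludwig, *The Kodaira dimension of the moduli space of Prym varieties*, J. Eur. Math. Soc. 12 (2010).
- [H1] J. Harer, *The second homology group of the mapping class group of an orientable surface*, Invent. Math. 72 (1983).
- [H2] J. Harer, *Stability of the homology of the mapping class groups of orientable surfaces*, Ann. of Math. 121 (1985).
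- [M] D. Mumford, *Theta characteristics of an algebraic curve*, Ann. Sci. École Norm. Sup. 4 (1971).
- [PW] S. Payne, T. Willwacher, *The Prym–Green conjecture in even genera up to 30*, arXiv:2610.05646.
- [S] A. Suciu, *Poincaré duality and resonance varieties*, Proc. Roy. Soc. Edinburgh Sect. A 150 (2020).
- [V] C. Voisin, *Green's generic syzygy conjecture for curves of even genus lying on a K3 surface*, J. Eur. Math. Soc. 4 (2002).
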